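\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\1}{{\bf 1}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\id}{{\rm id}}
\newcommand{\de}{{\rm d}}
\newcommand{\ie}{{\rm i}}
\renewcommand{\gg}{{\mathfrak g}}
\newcommand{\Dc}{{\mathcal D}}
\newcommand{\Hc}{{\mathcal H}}
\newcommand{\Tc}{{\mathcal T}}
\newcommand{\Xc}{{\mathcal X}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}

\begin{document}

\title[Smooth Banach structure on metric groups]{Smooth Banach structure on metric groups:
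Hilbert's fifth problem and the Radon--Nikod\'ym property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize, without any differentiability assumption, the topological groups that are
Banach-Lie groups modeled on spaces with the Radon--Nikod\'ym property, and in particular the
Hilbert-Lie groups. They are the groups with a complete left-invariant metric for which the powers
of small elements grow linearly, and which near the identity is quasiconvex and admits a
bi-Lipschitz embedding into such a space. The main tool is a differentiation theorem, by which
every Lipschitz curve is almost everywhere tangent to a one-parameter subgroup. This theorem does
not need the growth condition. It produces a tangent Banach space, an adjoint representation and,
when the latter is norm continuous, a structure of Q-group. For bi-invariant metrics and
superreflexive spaces, the growth condition can be replaced by the uniform absence of small
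subgroups. Examples show that none of the conditions in the characterization can be omitted.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

There are two classical ways of looking for a Banach-Lie group: one starts either from a Lie
algebra or from a topological group. The first way is obstructed by the non-enlargible Lie algebras
of \cite{EK64}. Belti\c t\u a and Pelletier \cite{BP23} removed that obstruction by admitting group
objects among certain quotients of Banach manifolds. Their H-groups include the Q-groups of Barre
\cite{Ba73}, for instance the quotients of Banach-Lie groups by pseudo-discrete normal subgroups.
The second way is Hilbert's fifth problem. A topological group carries at most one Banach-Lie
structure \cite[Th. IV.1.18]{Ne06}, and one asks how to recognize that it carries one. For locally
compact groups this was settled by Gleason, Montgomery and Zippin \cite{Gl52,MZ55}. Their arguments
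rest on compactness and on Haar measure, and both are missing in infinite dimensions.

This paper addresses the second problem. Birkhoff \cite{Bi38} proved that a group with a
continuously differentiable multiplication on a Banach manifold is analytic; see \cite{GN26} for
the history. Enflo studied groups that are differentiable in one variable \cite{En69}. For
commutative groups he showed how the geometry of the model space can replace differentiability in
the construction of square roots \cite{En70}; see also \cite[Ch. 17]{BL00}. More recently,
Rosendal \cite{Ro18} investigated the groups satisfying condition (E) below. Under an additional
hypothesis on the set of squares, he proved that their small elements lie on one-parameter
subgroups. We know of no earlier theorem that produces a smooth structure on a noncommutative
infinite-dimensional group from metric hypotheses of the following kind.

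Let $d$ be a left-invariant metric defining the topology of a group $G$, and write
$|g|:=d(\1,g)$. We consider three conditions, in which $C\ge1$ is a constant.
\begin{enumerate}
\item[(E)] \emph{Escape:} $|g^n|\ge n|g|/C$ whenever $n\ge 1$ and $n|g|\le 1/C$.
\item[(P)] \emph{Short paths:} every $g$ near $\1$ is joined to $\1$ by a curve of length at most
$C|g|$.
\item[(R)] Some neighbourhood of $\1$ has a bi-Lipschitz embedding into a Banach space $\Xc$ with
the Radon--Nikod\'ym property.
\end{enumerate}
Among locally compact groups, the existence of a metric satisfying (E) characterizes the Lie groups
\cite[Ch. 3 and 5]{Ta14}. The spaces allowed in (R) include all reflexive spaces and all separable
duals, and the embedding is not required to be open or to respect any algebraic operation.

Our main result (Theorem~\ref{Hilbert_V}) is that \emph{a topological group is a Banach-Lie group
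whose Lie algebra has the Radon--Nikod\'ym property if and only if it has a complete left-invariant
metric satisfying {\rm(E)}, {\rm(P)} and {\rm(R)}}. Taking $\Xc$ to be a Hilbert space
characterizes the Hilbert-Lie groups. It follows, for example, that a topological group is a
Banach-Lie group as soon as it has a chart in such a space $\Xc$ with
$\|xy-x-y\|\le\varepsilon\|y\|$ near $0$ for one $\varepsilon<1$ (Corollary~\ref{charts}). If the
metric is bi-invariant and $\Xc$ is superreflexive, then (E) can be replaced by Enflo's purely
topological condition that $G$ be uniformly free from small subgroups (Theorem~\ref{biinvariant}).

The main step is to find a tangent space. Differentiating a curve in $\Xc$ says nothing about the
group law. Instead we traverse the increments of the curve in random orders that leave its endpoint
unchanged, and obtain a bounded martingale in $\Xc$. Its convergence forces neighbouring increments
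to be almost equal, so that the curve is almost everywhere tangent to a one-parameter subgroup
(Theorem~\ref{differentiation}). Applied to the product of two one-parameter subgroups, this fact
yields both their sum and the commutativity of that sum. The idea of turning branching paths into
martingales comes from the metric theory of the Radon--Nikod\'ym property, particularly from
\cite{Os14}; see also \cite{CK09}. The differentiation theorem does not use (E), and the groups
of \cite{Ba73,BP23} reappear at this level of generality: if the adjoint representation is norm
continuous, then $G$ is a Q-group (Theorem~\ref{Q_group}).

The paper is organized as follows. Section~\ref{Sect2} introduces Lipschitz groups and their
one-parameter subgroups. Section~\ref{Sect3} contains the differentiation theorem and the
construction of the tangent space. In Section~\ref{Sect4} we construct the Q-atlas, and in
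Section~\ref{Sect5} we prove the characterizations of Banach-Lie groups. Section~\ref{Sect6} gives
the counterexamples and records two questions that we leave open.

\subsection*{General notation}
Banach spaces are real unless otherwise stated. A \emph{metric} on a topological group is always
left-invariant and defines the topology. Thus $|g^{-1}|=|g|$ and $|gh|\le|g|+|h|$. We write
$B(R):=\{g\mid |g|\le R\}$. A \emph{curve} is a Lipschitz map defined on a compact interval, and
$\ell(c)$ is its length. The speed $|\dot c|(t):=\lim_{h\to0}d(c(t+h),c(t))/|h|$ exists almost
everywhere and its integral is $\ell(c)$ \cite[\S 2.7]{BBI01}. We write RNP for the
Radon--Nikod\'ym property.

\section{Lipschitz groups}\label{Sect2}

In this section we recall the facts on Banach spaces that are needed later, reduce our problem to
length metrics, and define a complete metric space of one-parameter subgroups.

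\subsection{Banach spaces with the Radon--Nikod\'ym property}
The following results can be found in \cite{BL00} and \cite{Pi16}.
\begin{enumerate}[(B1)]
\item A Banach space has the RNP if and only if every curve in it is differentiable almost
everywhere. In such a space every uniformly bounded martingale converges in $L^1$, and every
Lipschitz map defined on $\RR^n$ is differentiable almost everywhere.
\item A Banach space is superreflexive if and only if it has an equivalent uniformly convex norm.
Its ultrapowers are then superreflexive, hence have the RNP.
\item If all finite-dimensional subspaces of a Banach space embed linearly, with uniformly bounded
distortion, into one superreflexive space (respectively, Hilbert space), then that Banach space is
superreflexive (respectively, isomorphic to a Hilbert space).
\end{enumerate}

\subsection{Definition and first properties of Lipschitz groups}
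We need one more condition on a metric. It says that the multiplication is Lipschitz near
$(\1,\1)$.
\begin{enumerate}
\item[(L)] There is a constant $C$ with $|ghg^{-1}|\le C|h|$ for all $g,h$ near $\1$.
\end{enumerate}

\begin{definition}
A \emph{Lipschitz group} is a topological group with a complete length metric satisfying (L). It is
an \emph{RN-group} if it also satisfies (R).
\end{definition}

The first assertion of the next lemma is known; see \cite{Ro18}.

\begin{lemma}\label{reduction}
Let $d$ be a complete metric on a topological group $G$.
\begin{enumerate}[{\rm(i)}]
\item Condition {\rm(E)} implies {\rm(L)}, and it implies that $G$ has no small subgroups.
\item If {\rm(P)} and {\rm(L)} hold, then the identity component $G_0$ is open. It is a Lipschitz
group for the length metric induced by $d$, and that metric is bi-Lipschitz equivalent to $d$
near~$\1$. In particular it inherits each of {\rm(E)} and {\rm(R)} from $d$.
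\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $0<|k|\le1/C$ and $n$ is the largest integer with $n|k|\le1/C$, then $|k^n|\ge1/(2C^2)$.
This excludes small subgroups. Apply it to $k=ghg^{-1}$, where $|g|\le1/(8C^2)$ and
$0<|h|\le1/(2C)$. Since $|k^n|\le2|g|+n|h|$, we get $n|h|\ge1/(4C^2)$. Hence
$|k|\le1/(Cn)\le4C|h|$.

(ii) The endpoints of the curves starting at $\1$ form a connected subgroup, which is open by (P)
and therefore equals $G_0$. The induced length metric is at least $d$, and it is at most $Cd$ for
nearby points. The remaining assertions follow.
\end{proof}

\begin{lemma}\label{constants}
In a Lipschitz group there are constants $\Lambda_R\ge1$, increasing with $R$, such that right
translation and conjugation by any element of $B(R)$ are $\Lambda_R$-Lipschitz on $G$. Moreover,
\begin{equation}\label{telescope}
d(a_1\cdots a_n,b_1\cdots b_n)\le\Lambda_R\sum_{i=1}^n d(a_i,b_i)
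\qquad\text{if }\sum_{i=1}^n|b_i|\le R.
\end{equation}
\end{lemma}

\begin{proof}
For $g$ near $\1$, conjugation by $g$ is $C$-Lipschitz on short distances, hence on all distances
because $d$ is a length metric. Every element of $B(R)$ is a product of a bounded number of such
elements. Right translations differ from conjugations by left translations. For \eqref{telescope},
replace $a_n,a_{n-1},\dots,a_1$ successively by $b_n,b_{n-1},\dots,b_1$.
\end{proof}

In particular, products and inverses of curves are curves.

\subsection{One-parameter subgroups}
For a Lipschitz group $G$, let $\gg$ be the set of all Lipschitz homomorphisms $X\colon\RR\to G$.
For $\lambda\in\RR$ and $g\in G$ we define
$$\exp X:=X(1),\qquad(\lambda X)(t):=X(\lambda t),\qquad(\Ad(g)X)(t):=gX(t)g^{-1}.$$
Since $t\mapsto|X(t)|$ is subadditive, we have
$$\|X\|:=\sup_{t\ne0}\frac{|X(t)|}{|t|}=\lim_{t\to0}\frac{|X(t)|}{|t|}.$$
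We also set $D(X,Y):=\limsup_{h\to0}d(X(h),Y(h))/|h|$.

\begin{lemma}\label{complete}
The function $D$ is a complete metric on $\gg$, and
\begin{equation}\label{exp_Lip}
d(X(t),Y(t))\le\Lambda_R|t|D(X,Y)\qquad\text{if }|t|\,\|Y\|\le R.
\end{equation}
\end{lemma}

\begin{proof}
Apply \eqref{telescope} with $a_i=X(t/n)$ and $b_i=Y(t/n)$, and let $n\to\infty$. This gives
\eqref{exp_Lip}, so $D$ is a metric. For a Cauchy sequence $(X_n)$ the numbers $\|X_n\|$ are
bounded. By \eqref{exp_Lip} the sequence converges pointwise to some $X\in\gg$, and
$D(X_n,X)\le\Lambda_1\limsup_mD(X_n,X_m)\to0$.
\end{proof}

\section{Tangent spaces of RN-groups}\label{Sect3}

This section contains the differentiation theorem (Theorem~\ref{differentiation}) and the resulting
Banach space structure on $\gg$ (Proposition~\ref{tangent}). Throughout, $G$ is an RN-group.
Multiplying the metric by a constant does not affect these results. We may therefore fix a space
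$\Xc$ with the RNP and a map $f\colon B(5)\to\Xc$ such that
\begin{equation}\label{embedding}
d(x,y)\le\|f(x)-f(y)\|\le L\,d(x,y)\qquad\text{for all }x,y\in B(5).
\end{equation}

\subsection{Rearranging the increments of a curve}
Let $\Dc_k$ be the set of dyadic subintervals of $[0,1]$ of length $2^{-k}$, and let $\Dc_l(I)$ be
the set of elements of $\Dc_l$ contained in $I$. Given a $1$-Lipschitz curve $c\colon[0,1]\to G$,
we write $a_I:=c(\alpha)^{-1}c(\beta)$ for $I=[\alpha,\beta]$. For $k<l$ we define
$$\Omega(k,l):=2^{k-l}\sum_{I\in\Dc_k}\ \sum_{J,J'\in\Dc_l(I)}d(a_J,a_{J'}).$$

\begin{lemma}\label{martingale}
The numbers $\varepsilon_k:=\sup_{l>k}\Omega(k,l)$ tend to $0$ as $k\to\infty$.
\end{lemma}

\begin{proof}
It suffices to show that $\Omega(k_m,k_{m+1})\to0$ for every sequence $0=k_0<k_1<\cdots$. A
\emph{state of stage $m$} is a triple $(I,p,q)$ with $I\in\Dc_{k_m}$ and $p,q\in G$, where
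$|p|,|q|\le\sum_{j<m}2^{-k_j}<2$. Its \emph{slope} is
$$M(I,p,q):=2^{k_m}\bigl(f(pa_Iq)-f(pq)\bigr)\in\Xc.$$
With $\Lambda:=\Lambda_2$, every slope has norm at most $L\Lambda$.

Fix a state $(I,p,q)$ of stage $m$, and write $k:=k_m$, $l:=k_{m+1}$ and $N=2n:=2^{l-k}$. Let
$J_1,\dots,J_N$ be the elements of $\Dc_l(I)$ from left to right. Set $a_\mu:=a_{J_\mu}$, so that
$a_I=a_1\cdots a_N$. For $0\le i,j\le n$ put
$$u_i:=p\,a_1\cdots a_i,\qquad v_j:=a_{N-j+1}\cdots a_N\,q.$$
We label the vertex $(i,j)$ of the grid $\{0,\dots,n\}^2$ by $u_iv_j$. Then $(0,0)$ has the label
$pq$ and $(n,n)$ has the label $pa_Iq$. To the edges we attach states of stage $m+1$:
\begin{align*}
(i,j)\to(i+1,j)&\quad\text{carries}\quad(J_{i+1},u_i,v_j),\\
(i,j)\to(i,j+1)&\quad\text{carries}\quad(J_{N-j},u_i,v_j).
\end{align*}
The slope of an edge is $2^l$ times the difference of the values of $f$ at the labels of its ends.
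Every monotone path from $(0,0)$ to $(n,n)$ has $N$ edges and carries each $J_\mu$ exactly once. By
telescoping, the mean of the slopes of its edges is $M(I,p,q)$.

Consider the $2(n+1)$ monotone paths
$$(0,0)\to(0,j)\to(n,j)\to(n,n)\quad\text{and}\quad(0,0)\to(j,0)\to(j,n)\to(n,n),$$
where $0\le j\le n$. Together they cover all edges. Choose one of them uniformly at random, then
choose one of its edges uniformly, and pass to the state carried by that edge. Each edge is chosen
with probability at least $1/(2(n+1)N)\ge1/(2N^2)$.

Starting from $([0,1],\1,\1)$, this rule defines a random sequence of states. The interval at
stage $m$ is uniformly distributed in $\Dc_{k_m}$, and the slopes $M_m$ form a uniformly bounded
martingale. By (B1),
\begin{equation}\label{increments}
{\bf E}\|M_{m+1}-M_m\|\to0.
\end{equation}

We now bound this expectation from below. For $0\le i,j<n$, by \eqref{embedding}, the slopes of the
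two edges leaving $(i,j)$ are at distance at least
$$2^l\,d(u_ia_{i+1}v_j,\,u_ia_{N-j}v_j)\ge2^l\Lambda^{-1}d(a_{i+1},a_{N-j}).$$
Given the state $(I,p,q)$, the conditional expectation of $\|M_{m+1}-M_m\|$ is therefore at least
$2^lS/(2N^2\Lambda)$, where $S:=\sum_{\mu\le n<\nu}d(a_\mu,a_\nu)$. Average the inequality
$d(a_\mu,a_{\mu'})\le d(a_\mu,a_\nu)+d(a_{\mu'},a_\nu)$ over $\nu>n$. This gives
$\sum_{\mu,\mu'\le n}d(a_\mu,a_{\mu'})\le2S$, and the same holds for the indices greater than $n$.
Hence $\sum_{\mu,\nu=1}^Nd(a_\mu,a_\nu)\le6S$. Since each $I$ has probability $2^{-k}$, we obtain
$${\bf E}\|M_{m+1}-M_m\|\ge\frac{\Omega(k_m,k_{m+1})}{12\Lambda},$$
and \eqref{increments} completes the proof.
\end{proof}

\subsection{The differentiation theorem}
We say that $X\in\gg$ is \emph{tangent} to a curve $c$ at $t$ if
$$\Delta(t,X):=\limsup_{h\to0}\frac{d(c(t+h),c(t)X(h))}{|h|}$$
vanishes. We have
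\begin{equation}\label{Delta}
D(X,Y)\le\Delta(t,X)+\Delta(t,Y),\qquad\Delta(t,X)\le\Delta(t,Y)+D(X,Y).
\end{equation}
In particular there is at most one such $X$, and we denote it by $\delta c(t)$.

\begin{theorem}\label{differentiation}
For every curve $c$ in an RN-group, the tangent $\delta c(t)$ exists for almost every $t$.
Moreover, $\delta c$ is almost everywhere the limit of a sequence of $\gg$-valued step functions.
\end{theorem}

\begin{proof}
After subdividing and rescaling, we may assume that $c\colon[0,1]\to G$ is $1$-Lipschitz. Let
$\Lambda:=\Lambda_1$. For non-dyadic $t$, write $a_l(t):=a_J$, where $t\in J\in\Dc_l$.

\emph{Step 1: Construction of one-parameter subgroups.}
For $l<m$, $I\in\Dc_l$ and $J\in\Dc_m(I)$, inequality \eqref{telescope} gives
$d(a_I,a_J^{2^{m-l}})\le\Lambda\sum_{J'\in\Dc_m(I)}d(a_{J'},a_J)$. Hence
$$\int_0^12^l\,d\bigl(a_l(t),a_m(t)^{2^{m-l}}\bigr)\,\de t\le\Lambda\,\Omega(l,m).$$
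Choose $l_1<l_2<\cdots$ with $\sum_i\varepsilon_{l_i}<\infty$. Let $\beta_i(t)$ be the above
integrand for $l=l_i$ and $m=l_{i+1}$. Then $\sum_i\beta_i(t)<\infty$ for almost every $t$, and we
call such points $t$ \emph{good}. If $s>0$ and $s2^{l_i}$ is an integer, then
$$d\bigl(a_{l_i}(t)^{s2^{l_i}},a_{l_{i+1}}(t)^{s2^{l_{i+1}}}\bigr)\le\Lambda_s\,s\,\beta_i(t).$$
For good $t$, the limit $X_t(s):=\lim_ia_{l_i}(t)^{s2^{l_i}}$ therefore exists for every dyadic
rational $s$. It is a homomorphism in $s$ and satisfies $|X_t(s)|\le|s|$. By completeness it extends
to an element $X_t\in\gg$ with $\|X_t\|\le1$. Furthermore,
\begin{equation}\label{good}
2^{l_i}d\bigl(a_{l_i}(t),X_t(2^{-l_i})\bigr)\le\Lambda\sum_{j\ge i}\beta_j(t)\to0.
\end{equation}

\emph{Step 2: Approximation on dyadic intervals.}
Fix $k$. For $t\in I\in\Dc_k$ and $l_i>k$, put $w_i(t):=\sum_{J\in\Dc_{l_i}(I)}d(a_J,a_{l_i}(t))$.
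Then $2^k\int_0^1w_i=\Omega(k,l_i)\le\varepsilon_k$, so $w:=\liminf_iw_i$ satisfies
$2^k\int_0^1w\le\varepsilon_k$ by Fatou's lemma. In each $I\in\Dc_k$ choose a good point $t_I$ with
$w(t_I)\le2^k\int_Iw$, and set $Y_I:=X_{t_I}$. By \eqref{good},
\begin{equation}\label{polygon}
\sum_{I\in\Dc_k}\liminf_{i\to\infty}\sum_{J\in\Dc_{l_i}(I)}d\bigl(a_J,Y_I(2^{-l_i})\bigr)
\le\varepsilon_k.
\end{equation}
Define the curve $b_I(t):=c(t)Y_I(-t)$ for $t\in I$. The element $b_I(t)^{-1}b_I(t+h)$ is the
conjugate of $Y_I(-h)c(t)^{-1}c(t+h)$ by $Y_I(t+h)\in B(1)$. Thus the distances
$$d(b_I(t),b_I(t+h))\quad\text{and}\quad d(c(t)^{-1}c(t+h),Y_I(h))$$
agree up to a factor $\Lambda$. The length of $b_I$ is the limit of the lengths of its dyadic
polygons, so \eqref{polygon} gives $\sum_I\ell(b_I)\le\Lambda\varepsilon_k$. The same comparison
gives $\Delta(t,Y_I)\le\Lambda|\dot b_I|(t)$ for almost every $t\in I$.

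\emph{Step 3: Passage to the limit.}
Let $\eta_k$ be the step function equal to $Y_I$ on $I\in\Dc_k$. By Step 2, the function
$\Delta(t,\eta_k(t))$ is bounded almost everywhere by a function whose integral is at most
$\Lambda^2\varepsilon_k$. Along a subsequence, it therefore tends to $0$ almost everywhere. For such
$t$, by \eqref{Delta} and Lemma~\ref{complete}, that subsequence of $\eta_k(t)$ converges in $\gg$,
and its limit is tangent to $c$ at~$t$.
\end{proof}

\subsection{The tangent Banach space}

\begin{proposition}\label{tangent}
For all $X,Y\in\gg$ there is a unique element $X+Y\in\gg$ with
\begin{equation}\label{sum}
d\bigl((X+Y)(h),X(h)Y(h)\bigr)=o(h)\quad\text{as }h\to0.
\end{equation}
With this addition, $(\gg,\|\cdot\|)$ is a Banach space, and $D(X,Y)=\|X-Y\|$. The map $\Ad$ is a
linear representation of $G$ on $\gg$ with $\|\Ad(g)\|\le\Lambda_{|g|}$. For each $Y\in\gg$, the
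group $t\mapsto\Ad(Y(t))$ is strongly continuous.
\end{proposition}

\begin{proof}
The maps $u\colon\RR\to G$ with $|u(h)|=O(h)$ at $0$ form a group under pointwise multiplication.
By (L), those with $|u(h)|=o(h)$ form a normal subgroup. Let $\Tc$ be the quotient group. By
\eqref{exp_Lip} we may regard $\gg$ as a subset of $\Tc$. The rescalings $u\mapsto u(\lambda\,\cdot)$
and the conjugations by fixed elements of $G$ induce endomorphisms of $\Tc$ that preserve $\gg$.

For $c(t):=X(t)Y(t)$ we have
\begin{equation}\label{XY}
c(t)^{-1}c(t+h)=Y(-t)\,X(h)Y(h)\,Y(t).
\end{equation}
By Theorem~\ref{differentiation}, $c$ has a tangent $Z$ at some point $t$. Then $\Ad(Y(t))Z$
satisfies \eqref{sum}. Thus $\gg$ is a subgroup of $\Tc$, in which the inverse of $X$ is $(-1)X$. On
$\gg$, the rescaling by $2$ coincides with the squaring map. So squaring is an endomorphism of the
group $\gg$, which is therefore commutative.

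The vector space axioms and the linearity of $\Ad(g)$ now follow from the first paragraph and the
identity $X((\lambda+\mu)h)=X(\lambda h)X(\mu h)$. We have
$D(X,Y)=\lim_{h\to0}|X(-h)Y(h)|/|h|=\|Y-X\|$, so $\gg$ is a Banach space by Lemma~\ref{complete}.
The bound on $\Ad(g)$ follows from Lemma~\ref{constants}.

Finally, put $T(t):=\Ad(Y(-t))$. By \eqref{XY} we have $\delta c(t)=T(t)(X+Y)=T(t)X+Y$. Hence
$t\mapsto T(t)X$ is locally bounded and, by Theorem~\ref{differentiation}, Bochner measurable.
Since translations are continuous in $L^1$,
$$\|T(u)X-X\|\le\Lambda_{\|Y\|}\int_0^1\|T(s+u)X-T(s)X\|\,\de s\to0\quad\text{as }u\to0.\qedhere$$
\end{proof}

\begin{corollary}\label{calculus}
For every curve $c\colon[0,1]\to G$ we have $\delta c\in L^\infty([0,1],\gg)$ and
$\ell(c)=\int_0^1\|\delta c\|$. For any two curves,
\begin{equation}\label{product}
\delta(c_1c_2^{-1})=\Ad(c_2)(\delta c_1-\delta c_2)\quad\text{almost everywhere}.
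\end{equation}
If $c_1(0)=c_2(0)=\1$ and $\ell(c_2)\le R$, then
\begin{equation}\label{stability}
d(c_1(1),c_2(1))\le\Lambda_R^2\int_0^1\|\delta c_1-\delta c_2\|.
\end{equation}
Thus a curve is determined by its initial point and its tangents. Moreover, every $g\in G$ is a
limit of products $\exp X_1\cdots\exp X_n$ with $\sum_i\|X_i\|\le2|g|$.
\end{corollary}

\begin{proof}
We have $\|\delta c\|=|\dot c|$ wherever $\delta c$ exists. The increment of $c_1c_2^{-1}$ from $t$
to $t+h$ is $c_2(t)\,\alpha_1(h)\alpha_2(h)^{-1}c_2(t)^{-1}$, where
$\alpha_i(h):=c_i(t)^{-1}c_i(t+h)$. This gives \eqref{product}. Estimating the length of
$c_1c_2^{-1}$ and conjugating its endpoint by $c_2(1)^{-1}$ gives \eqref{stability}.

For the last assertion, join $\1$ to $g\ne\1$ by a curve $c$ with $\ell(c)<2|g|$, and approximate
$\delta c$ in $L^1$ by step functions. A step function $\eta$ is the tangent field of a curve from
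$\1$ to a product $\exp X_1\cdots\exp X_n$ with $\sum_i\|X_i\|=\int\|\eta\|$. Now use
\eqref{stability}.
\end{proof}

The next lemma is the usual linearization of bi-Lipschitz embeddings; cf.\ \cite[Ch. 7]{BL00}.

\begin{lemma}\label{model}
If $\Xc$ is superreflexive, then so is $\gg$. If $\Xc$ is a Hilbert space, then $\gg$ is isomorphic
to a Hilbert space.
\end{lemma}

\begin{proof}
Let $F(X)$ be the class of the sequence $n\bigl(f(X(1/n))-f(\1)\bigr)$, defined for large $n$, in a
free ultrapower of $\Xc$. By \eqref{embedding} we have $\|X-Y\|\le\|F(X)-F(Y)\|\le L\|X-Y\|$. By
(B1) and (B2), the restriction of $F$ to any finite-dimensional subspace has a point of
differentiability. The derivative at that point is a linear embedding with the same bounds, and
(B3) applies.
\end{proof}

\section{Q-group structures on RN-groups}\label{Sect4}

In this section we show that an RN-group $G$ has a smooth structure, in the sense of Q-manifolds,
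as soon as its adjoint representation is norm continuous (Theorem~\ref{Q_group}). For $Z\in\gg$ we
denote by $\ad Z$ the generator of the strongly continuous group $t\mapsto\Ad(Z(t))$.

\subsection{Norm continuity of the adjoint representation}

\begin{lemma}\label{norm_cont}
The following conditions are equivalent.
\begin{enumerate}[{\rm(a)}]
\item $\|\Ad(g)-\id\|\to0$ as $g\to\1$.
\item There is a constant $K$ such that every $\ad Z$ is bounded, with $\|\ad Z\|\le K\|Z\|$.
\end{enumerate}
If they hold, then $Z\mapsto\ad Z$ is linear.
\end{lemma}

\begin{proof}
Assume (a), so that all the operators $\ad Z$ are bounded. Choose $r>0$ with
$\|\Ad(g)-\id\|\le1/2$ on $B(r)$. If $\|Z\|=r$, then $\log\Ad(Z(t))=t\ad Z$ for small $t$, hence for
$0\le t\le1$ by analyticity. Thus $\|\ad Z\|\le\log2$, and (b) follows by homogeneity.

Assume (b), let $g\in G$, and put $\beta:=e^{2K|g|}-1$. By Corollary~\ref{calculus} there are
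$g_n\to g$ with $\|\Ad(g_n)-\id\|\le\beta$. For $\|X\|=1$ and $|t|\le1$, inequality \eqref{exp_Lip}
gives $d(g_nX(t)g_n^{-1},X(t))\le\Lambda_1|t|\beta$. Letting $n\to\infty$ and then $t\to0$, we
obtain
$$\|\Ad(g)-\id\|\le\Lambda_1\bigl(e^{2K|g|}-1\bigr).$$
This proves (a). Together with \eqref{sum} it also gives
$e^{h\ad(X+Y)}=e^{h\ad X}e^{h\ad Y}+o(h)$, so $\ad$ is additive.
\end{proof}

For the rest of this section we assume these conditions. Then
$$\kappa(X):=\int_0^1e^{-t\ad X}\,\de t$$
is an analytic operator-valued function on $\gg$, with $\kappa(0)=\id$ and $\kappa(\lambda X)X=X$
for all $\lambda\in\RR$.

\begin{lemma}\label{dexp}
If a curve $W$ in $\gg$ is differentiable at $t$, then
$\delta(\exp W)(t)=\kappa(W(t))\dot W(t)$.
\end{lemma}

\begin{proof}
By \eqref{exp_Lip} the map $\exp$ is Lipschitz on bounded sets, so it suffices to treat
$W(s)=X+sZ$ at $s=0$. Put $u_s(t):=\exp(t(X+sZ))\exp(-tX)$. By \eqref{product} we have
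$\delta u_s=s\zeta$, where $\zeta(t):=e^{t\ad X}Z$. We claim that
$$d\Bigl(u_s(1),\exp\Bigl(s\int_0^1\zeta\Bigr)\Bigr)=o(s).$$
For a step function $\eta$ in place of $\zeta$, the corresponding curve ends at
$X_1(s)\cdots X_n(s)$ with $\sum_iX_i=\int\eta$, and the claim follows from \eqref{sum}. By
\eqref{stability} and \eqref{exp_Lip}, passing from $\eta$ to $\zeta$ changes both endpoints by at
most a constant times $|s|\int\|\zeta-\eta\|$. This proves the claim. Now $\exp(-X)\exp(X+sZ)$ is
the conjugate of $u_s(1)$ by $\exp(-X)$, and $e^{-\ad X}\int_0^1\zeta=\kappa(X)Z$.
\end{proof}

\subsection{Construction of the Q-atlas}
Choose a ball $V:=\{X\in\gg\mid\|X\|<r\}$ on which $\|\kappa(X)-\id\|\le1/2$. Then
$X\mapsto\kappa(X)^{-1}$ is smooth, Lipschitz and bounded by $2$ on $V$.

\begin{lemma}\label{lifting}
Let $c\colon[0,1]\to G$ be a curve with $c(0)=\exp X$ and $\|X\|+2\ell(c)<r$. Then the equation
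\begin{equation}\label{ODE}
W(t)=X+\int_0^t\kappa(W(s))^{-1}\delta c(s)\,\de s
\end{equation}
has a unique solution $W\colon[0,1]\to V$. It satisfies $\exp W=c$ and $\|W(1)-X\|\le2\ell(c)$. In
particular, $\exp\colon V\to G$ is an open map.
\end{lemma}

\begin{proof}
Picard iteration gives a unique local solution. It stays in $V$ and extends to $[0,1]$ because
$\|\dot W\|\le2\|\delta c\|$. By Lemma~\ref{dexp} we have $\delta(\exp W)=\delta c$, so $\exp W=c$
by Corollary~\ref{calculus}. Since $d$ is a length metric, for small $\varepsilon$ the image of the
open ball of radius $2\varepsilon$ about $X$ contains the open ball of radius $\varepsilon$ about
$\exp X$.
\end{proof}

For $\|X\|+2\|Y\|<r$, let $m(X,Y)$ be the value at $t=1$ of the solution of
$\dot W=\kappa(W)^{-1}Y$ with $W(0)=X$. The map $m$ is smooth, and $m(X,0)=X$. The derivative of
$m(X,\cdot)$ at $0$ is the invertible operator $\kappa(X)^{-1}$. Lemma~\ref{lifting}, applied to
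$c(t)=\exp X\exp tY$, gives
\begin{equation}\label{mult}
\exp m(X,Y)=\exp X\exp Y,\qquad\|m(X,Y)\|\le\|X\|+2\|Y\|.
\end{equation}

We recall from \cite{Ba73} and \cite[\S 2]{BP23} that a surjection $\pi$ from a Banach manifold $M$
onto a set is a \emph{Q-atlas} if it has the following two properties.
\begin{enumerate}[(Q1)]
\item Whenever $\pi(p)=\pi(p')$, some local diffeomorphism $h$ of $M$ maps $p$ to $p'$ and
satisfies $\pi\circ h=\pi$ on its domain.
\item If $f_1,f_2$ are smooth maps from a Banach manifold into $M$ and $\pi\circ f_1=\pi\circ f_2$,
then the set where $f_1=f_2$ is open.
\end{enumerate}
A \emph{Q-group} is a group with a Q-atlas for which $(x,y)\mapsto xy^{-1}$ has smooth local lifts.
Every Q-group is an H-group in the sense of \cite{BP23}.

\begin{theorem}\label{Q_group}
Let $G$ be an RN-group whose adjoint representation is norm continuous, for instance a commutative
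RN-group.
\begin{enumerate}[{\rm(i)}]
\item The group $G$ is a Q-group modeled on $\gg$, and its topology is the quotient topology of its
Q-atlas.
\item If $G$ has no small subgroups, then it is a Banach-Lie group with Lie algebra $\gg$ and
exponential map $\exp$. The latter is bi-Lipschitz near $0$, and $\gg$ has the RNP.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) Let $M$ be the disjoint union of the copies $\{g\}\times V$ of $V$, for $g\in G$. Define
$\pi(g,X):=g\exp X$. This map is continuous, surjective and open. Near a point $p=(g,X)$ we use the
local parametrization $Y\mapsto(g,m(X,Y))$. By \eqref{mult}, in these coordinates $\pi$ reads
$Y\mapsto\pi(p)\exp Y$.

If $\pi(p)=\pi(p')$, then the map that is the identity in the coordinates at $p$ and $p'$ satisfies
(Q1). For (Q2), suppose that $f_1$ and $f_2$ agree at a point, and let $\gamma$ be a short smooth
curve issuing from it. Write $f_i\circ\gamma=(g,W_i)$. Then $\exp W_1=\exp W_2$. By
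Lemma~\ref{dexp}, both $W_i$ solve the same equation \eqref{ODE}, so $W_1=W_2$. Hence $f_1=f_2$ near
the given point. Finally, the identity
$$(x\exp X)(y\exp Y)^{-1}=xy^{-1}\exp\bigl(\Ad(y)\,m(X,-Y)\bigr)$$
provides smooth local lifts of the group operation.

(ii) Choose $0<\rho<r/3$ such that $B(3\rho)$ contains no nontrivial subgroup. If $\|Z\|\le3\rho$
and $\exp Z=\1$, then $Z(\RR)=Z([0,1])\subseteq B(3\rho)$, so $Z=0$.

Suppose that $\|X\|,\|Y\|<\rho$ and $\exp X=\exp Y$. By \eqref{mult} and the preceding remark,
$m(Y,-X)=0$. Thus the solution of $\dot W=-\kappa(W)^{-1}X$ with $W(0)=Y$ satisfies $W(1)=0$. The
curve $(1-t)X$ solves the same equation with the same final value, so $X=Y$. Therefore $\exp$ is a
homeomorphism near $0$, and $\pi$ is a local homeomorphism in the coordinates used in (i). These
coordinates form a smooth atlas of $G$ in which the group operation is smooth, and $\exp$ is the
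exponential map.

Let $\|X\|,\|Y\|<\rho/6$. Lift a curve $c$ from $\exp X$ to $\exp Y$, with $\ell(c)<\rho/3$, by
Lemma~\ref{lifting}. By injectivity the lift ends at $Y$. Hence $\|X-Y\|\le2d(\exp X,\exp Y)$, and
$\exp$ is bi-Lipschitz near $0$. Likewise, every sufficiently short curve $W$ in $\gg$ starting at
$0$ coincides with the lift \eqref{ODE} of $\exp W$. It is therefore differentiable almost
everywhere, and $\gg$ has the RNP by (B1).
\end{proof}

\section{Hilbert's fifth problem}\label{Sect5}

This section contains the main results. We first show that the escape condition forces the adjoint
representation to be norm continuous, and deduce the characterization of Banach-Lie groups
(Theorem~\ref{Hilbert_V}). We then derive the escape condition from a topological one when the
metric is bi-invariant (Theorem~\ref{biinvariant}).

\subsection{Groups satisfying the escape condition}
Step 2 of the following proof is a quantitative form of an argument of Kato \cite{Ka70}. For the
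standard facts on strongly continuous groups we refer to \cite{EN00}.

\begin{proposition}\label{escape}
The adjoint representation of an RN-group satisfying {\rm(E)} is norm continuous.
\end{proposition}

\begin{proof}
Let $C$ be the constant in (E), and let $\Lambda:=\Lambda_1$.

\emph{Step 1: There are $\theta>0$ and $0<r_0\le1$ such that}
\begin{equation}\label{below}
\|X+\Ad(g)X\|\ge\theta\|X\|\qquad\text{for all }g\in B(r_0)\text{ and }X\in\gg.
\end{equation}
If $\|Y\|\le1/C$, apply (E) to $Y(1/n)$ and let $n\to\infty$. This gives $|\exp Y|\ge\|Y\|/C$. Now
let $\|X\|=1/(2C)$. Using \eqref{exp_Lip}, we obtain
\begin{align*}
C^{-2}\le|\exp2X|
&\le d\bigl(\exp(-X),\exp(\Ad(g)X)\bigr)+d\bigl(g(\exp X)g^{-1},\exp X\bigr)\\
&\le\Lambda\|X+\Ad(g)X\|+(\Lambda+1)|g|.
\end{align*}
So \eqref{below} holds with $r_0=1/(2C^2(\Lambda+1))$ and $\theta=1/(C\Lambda)$.

\emph{Step 2: The generators are uniformly bounded.}
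Let $\|Z\|=1$. Complexify $\gg$ with the norm
$\|X+\ie Y\|:=\sup_\phi\|X\cos\phi-Y\sin\phi\|$, which preserves operator norms and the bound
\eqref{below}. Let $T(t)$ be the complexification of $\Ad(Z(t))$, and let $A$ be its generator. All
constants below are independent of $Z$.

We have $\|T(t)\|\le\Lambda e^{\omega|t|}$ with $\omega:=\log\Lambda$. Hence every $z=a+\ie b$ with
$|a|>\omega$ lies in the resolvent set, and
\begin{equation}\label{HY}
\|(z-A)^{-1}\|\le\Lambda/(|a|-\omega).
\end{equation}
Let $|b|\ge\pi/r_0$ and $t:=\pi/|b|$. For $x$ in the domain of $A$,
$$-(x+T(t)x)=e^{-\ie bt}T(t)x-x=\int_0^te^{-\ie bs}T(s)(A-\ie b)x\,\de s.$$
By \eqref{below} it follows that $\|(A-\ie b)x\|\ge2\gamma|b|\,\|x\|$, where
$\gamma:=\theta/(2\pi\Lambda)$. Thus $\|(z-A)x\|\ge\gamma|b|\,\|x\|$ if moreover $|a|\le\gamma|b|$.
Using \eqref{HY} in the region $|a|>\gamma|b|$, we obtain constants $R_0,K_0$ with
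$$|z|\,\|x\|\le K_0\|(z-A)x\|\qquad\text{whenever }|z|\ge R_0.$$

Boundary points of the spectrum are approximate eigenvalues, so there are none in the connected set
$\{|z|\ge R_0\}$. This set meets the resolvent set and is therefore contained in it. The function
$\Phi(z):=z(z-A)^{-1}$ is holomorphic and bounded by $K_0$ there. Consequently
$\Phi(z)=A_0+A_1z^{-1}+\cdots$, and Cauchy's estimate gives $\|A_1\|\le K_0R_0$. As $z\to+\infty$
along the real axis, $\Phi(z)\to\id$ strongly, so $A_0=\id$. For $x$ in the domain of $A$ we then
have $Ax=\lim\Phi(z)Ax=\lim z(\Phi(z)x-x)=A_1x$. Since $A$ is closed and densely defined, $A=A_1$.
Hence $\|\ad Z\|\le K_0R_0$, and Lemma~\ref{norm_cont} applies.
\end{proof}

\begin{theorem}\label{Hilbert_V}
For a topological group $G$, the following conditions are equivalent.
\begin{enumerate}[{\rm(i)}]
\item $G$ is a Banach-Lie group whose Lie algebra has the Radon--Nikod\'ym property.
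\item The topology of $G$ is defined by a complete left-invariant metric satisfying {\rm(E)},
{\rm(P)} and {\rm(R)}.
\end{enumerate}
For every metric as in {\rm(ii)}, the exponential map is bi-Lipschitz near $0$. The equivalence
remains true if, in both {\rm(i)} and {\rm(R)}, the Radon--Nikod\'ym property is replaced by
superreflexivity, or by isomorphism to a Hilbert space.
\end{theorem}

\begin{proof}
Assume (ii). By Lemma~\ref{reduction}, the identity component $G_0$ is open. For the induced length
metric it is an RN-group satisfying (E), and it has no small subgroups. By
Proposition~\ref{escape} and Theorem~\ref{Q_group}, $G_0$ is a Banach-Lie group, its exponential map
is bi-Lipschitz near $0$, and its Lie algebra has the RNP. Conjugation by any element of $G$ is a
continuous automorphism of $G_0$, hence is smooth \cite[Th. IV.1.18]{Ne06}. Thus $G$ is a
Banach-Lie group. The two variants follow from Lemma~\ref{model}.

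The converse is standard; cf.\ \cite{ADM22}. A norm on the Lie algebra defines a left-invariant
Finsler distance on each component of $G$. Truncate it at $1$, and put distinct components at
distance $1$. In the left trivialization, the derivative of the exponential map is norm close to the
identity near $0$. So the exponential map is a bi-Lipschitz homeomorphism of a closed ball onto a
neighbourhood of $\1$. This gives completeness and (R). The identity $(\exp X)^n=\exp nX$ gives (E),
and the curves $t\mapsto\exp tX$ give (P).
\end{proof}

In the language of charts the theorem takes the following form.

\begin{corollary}\label{charts}
Let $G$ be a topological group. Identify a neighbourhood of $\1$ homeomorphically with a
neighbourhood of $0$ in a Banach space $\Xc$ with the RNP, so that $\1$ corresponds to $0$. Assume
that, for some constant $C$,
\begin{equation}\label{chart_cond}
C^{-1}\|y\|\le\|xy-x\|\le C\|y\|\qquad\text{and}\qquad\|x^n\|\ge C^{-1}n\|x\|
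\end{equation}
whenever $\|x\|,\|y\|$, respectively $n\|x\|$, are small enough. Then $G$ is a Banach-Lie group, and
it is a Hilbert-Lie group if $\Xc$ is a Hilbert space. This applies in particular if
$\|xy-x-y\|\le\varepsilon\|y\|$ for some $\varepsilon<1$ and all $x,y$ near $0$.
\end{corollary}

\begin{proof}
Fix a small symmetric neighbourhood $U$ of $\1$. Let $|g|$ be the minimum of $1$ and the infimum of
$\sum_i\max(\|x_i\|,\|x_i^{-1}\|)$ over all factorizations $g=x_1\cdots x_n$ with $x_i\in U$. Put
$d(g,h):=|g^{-1}h|$. The first condition in \eqref{chart_cond} gives $\|x^{-1}\|\le C\|x\|$. By
induction it also gives $\|x_1\cdots x_n\|\le C\sum_i\|x_i\|$ when the sum is small. Hence $|x|$ is
comparable to $\|x\|$ near $0$, and $d(x,y)$ is comparable to $\|x-y\|$. So $d$ is a complete metric
defining the topology, and it satisfies (P) and (R). The second condition in \eqref{chart_cond}
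gives (E), and Theorem~\ref{Hilbert_V} applies.

Under the last hypothesis, the first condition is clear. The second one follows from
$\|x^n-nx\|\le\sum_{j<n}\|x^jx-x^j-x\|\le\varepsilon n\|x\|$.
\end{proof}

\subsection{Bi-invariant metrics}
Following Enflo \cite{En70}, a topological group is \emph{uniformly free from small subgroups} if
it has an identity neighbourhood $U$ with the following property: for every identity neighbourhood
$U'$ there is $n$ such that $g,g^2,\dots,g^n\in U$ implies $g\in U'$. Every Banach-Lie group has this
property.

\begin{theorem}\label{biinvariant}
Let $G$ be a topological group with a complete bi-invariant metric satisfying {\rm(P)}. Assume that
some neighbourhood of $\1$ has a bi-Lipschitz embedding into a superreflexive Banach space. Then $G$
is a Banach-Lie group if and only if it is uniformly free from small subgroups.
\end{theorem}

\begin{proof}
Only the sufficiency needs a proof. By Lemma~\ref{reduction} we may assume that $G$ is an RN-group
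with a bi-invariant metric. It is enough to verify (E) for an equivalent metric.

By Lemma~\ref{model} and (B2), $\gg$ has an equivalent uniformly convex norm $\nu_0$. As in
\cite{BFGM07}, the norm $\nu(X):=\sup_g\nu_0(\Ad(g)X)$ is equivalent, uniformly convex and
$\Ad$-invariant. From now on, $d$ denotes the equivalent bi-invariant metric obtained by minimizing
$\int\nu(\delta c)$ over the curves $c$ joining two points.

\emph{Step 1: For every $g\in G$ there are $Y_j\in\gg$ with $\exp Y_j\to g$ and
$\limsup_j\nu(Y_j)\le|g|$.}
Let $|g|=2\lambda>0$ and $\eta>0$. After a bi-Lipschitz change of parameter, there is a curve
$c\colon[0,2]\to G$ from $\1$ to $g$ such that $\xi:=\delta c$ satisfies $\nu(\xi)\le\lambda+\eta$
almost everywhere. Consider the map
$$S(s,u):=c(s)c(u)^{-1}g\qquad\text{on }[0,1]\times[1,2].$$
It satisfies $S(0,2)=\1$ and $S(1,1)=g$. For $1<\tau<3$, the segment $s+u=\tau$ of this square
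projects to an $s$-interval of length $\sigma:=1-|\tau-2|$. By \eqref{product}, the speed of $S$
along the segment, measured by $\nu$, is $\nu(\xi(s)+\xi(\tau-s))$. Complete the segment to a path
from $(0,2)$ to $(1,1)$ by two pieces of the boundary. These have total length $2-2\sigma$, and $S$
has speed at most $\lambda+\eta$ on them. The image of the whole path has length at least
$2\lambda$, so
$$\int\bigl(2(\lambda+\eta)-\nu(\xi(s)+\xi(\tau-s))\bigr)\,\de s\le2\eta.$$
Integrating over $\tau$, we obtain
$$\int_0^1\!\int_1^2\bigl(2(\lambda+\eta)-\nu(\xi(s)+\xi(u))\bigr)\,\de u\,\de s\le4\eta.$$
The integrand is nonnegative. By uniform convexity, $\int_0^1\int_1^2\nu(\xi(s)-\xi(u))\,\de u\,\de s$
tends to $0$ as $\eta\to0$. Thus, with $Y:=\int_0^2\xi$, we have $\int_0^2\nu(\xi-Y/2)\to0$. By
\eqref{stability}, $d(g,\exp Y)\to0$, while $\nu(Y)\le|g|+2\eta$.

\emph{Step 2: Square roots depend continuously on squares.}
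This is a variant of the classical proof that square roots are unique; cf.\ \cite{MZ55,Ro18}. Choose
$\varepsilon>0$ such that $U=B(\varepsilon)$ has the property in the above definition. Let
$a,b\in B(\varepsilon/10)$, and put $e:=a^{-1}b$ and $\beta:=d(a^2,b^2)$. Since
$b^2=a^2(a^{-1}ea)e$, we have $d(a^{-1}ea,e^{-1})=\beta$. By bi-invariance,
$$d(a^{-1}e^na,e^{-n})\le n\beta,\qquad d(a^{-1}e^na,e^n)\le2|a|.$$
Hence $|e^{2n}|\le2|a|+n\beta$ and $|e^{2n+1}|\le2|a|+|e|+n\beta$. It follows that $e^j\in U$
whenever $j\ge1$ and $j\beta\le\varepsilon$. Consequently $d(a,b)\to0$ as $d(a^2,b^2)\to0$,
uniformly for $a,b\in B(\varepsilon/10)$.

\emph{Step 3: Escape.}
Let $2^k|g|\le\varepsilon/20$, and choose $Y_j$ as in Step 1 for the element $g^{2^k}$. For large
$j$ and $0\le i\le k$, the elements $\exp(2^{-i}Y_j)$ and $g^{2^{k-i}}$ lie in $B(\varepsilon/10)$.
By Step 2 and induction on $i$, we get $\exp(2^{-i}Y_j)\to g^{2^{k-i}}$. For $i=k$ this gives
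$|g|\le2^{-k}|g^{2^k}|$.

Now let $n|g|\le\varepsilon/40$, and choose $k$ with $n\le2^k<2n$. Then
$$|g^n|\ge|g^{2^k}|-(2^k-n)|g|\ge n|g|.$$
So (E) holds, and Theorem~\ref{Hilbert_V} completes the proof.
\end{proof}

\section{Examples of metric groups which are not Banach-Lie groups}\label{Sect6}

We finally show that no hypothesis in Theorem~\ref{Hilbert_V}(ii) is superfluous. For completeness
this is clear, since a proper dense subspace of a Hilbert space satisfies (E), (P) and (R). The
examples for the other three conditions are built from Hofmann's pseudo-discrete subgroup, which is
recalled in \cite[\S 5]{BP23}.

\begin{example}
For $1\le p<\infty$, let $H_p\subseteq L^p([0,1])$ be the closed subgroup of integer-valued
functions. It is complete and satisfies (E). It is path connected by the paths
$t\mapsto g\chi_{[0,t]}$. No nonzero element of $H_p$ is divisible by all integers, so $H_p$ has no
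nontrivial one-parameter subgroups and is not a Banach-Lie group.

For $p=1$ the above path has length $\|g\|_1$, so $H_1$ satisfies (E) and (P). Thus (R) cannot be
omitted, and Theorem~\ref{differentiation} fails for embeddings into $L^1$. The group $H_2$
satisfies (E) and (R), so (P) cannot be omitted.
\end{example}

\begin{example}
For a compact connected Lie group $K$ with a bi-invariant Riemannian distance, let $L^2([0,1],K)$ be
the group of classes of measurable maps, with the $L^2$-distance. This is a complete bi-invariant
length metric. A faithful representation of $K$ gives a bi-Lipschitz embedding into a Hilbert space.
So $L^2([0,1],K)$ is an RN-group. If $K\ne\{\1\}$, the maps supported in a set of small measure form
a small subgroup. Thus (E) cannot be omitted.

For $K=\RR/\ZZ$ we obtain the group $L^2([0,1])/H_2$. It is a Q-group by Theorem~\ref{Q_group}(i),
but not a Banach-Lie group.

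For $K={\rm SU}(2)$, choose $\gamma\in K$ and $0\ne x\in\mathfrak{su}(2)$ with $\Ad(\gamma)x=-x$. Let
$g$ be equal to $\gamma$ on a set $A$ of small positive measure and to $\1$ elsewhere. Then
$X(t):=\exp_K(t\chi_Ax)$ satisfies $\Ad(g)X=-X$. Hence the adjoint representation of an RN-group
need not be norm continuous.
\end{example}

\begin{example}
Let $\Hc$ be a complex Hilbert space with an orthonormal basis $(e_k)_{k\ge1}$, and let
$U_te_k:=e^{\ie kt}e_k$. The semidirect product $\Hc\rtimes_U\RR$ is a half-Lie group in the sense of
\cite{MN18}. Its left translations are isometries of the Hilbert space $\Hc\oplus\RR$, so it is
complete and satisfies (P) and (R). It has no small subgroups. However, for fixed $\varepsilon>0$
the elements $g_k:=(\varepsilon e_k,\pi/k)$ satisfy $g_k^2=(0,2\pi/k)$. So the group is not uniformly
free from small subgroups, and it is not a Banach-Lie group. Therefore (E) cannot be weakened to the
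mere absence of small subgroups, even for groups that are Hilbert manifolds.
\end{example}

\begin{remark}
Two natural questions are not answered here. We do not know whether bi-invariance can be weakened to
(L) in Theorem~\ref{biinvariant}. Nor do we know whether a Lipschitz group can have small subgroups
if it is locally bi-Lipschitz homeomorphic to an open subset of a Hilbert space.
\end{remark}

\end{document}
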